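\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newenvironment{reminder}[1]{\smallskip

\noindent{\bf Reminder of #1. }\em}{\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\def\Patrascu{P\u{a}tra\c{s}cu}
\def\PPU{PP$^{\cup}$}

\begin{document}

\title{Hardness of exhaustive evaluation implies polynomial\\ cell-probe lower bounds for dynamic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\small
Conjectures about running time have given polynomial lower bounds for dynamic problems on the RAM. In the cell-probe model, where computation is free, the best bounds for the same problems are about $\log^2 m$. We show that a conjecture about running time gives polynomial lower bounds in the cell-probe model itself.

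The conjecture is that, for some constants $C$ and $\gamma>0$, the truth table of a branching program with $n$ variables and size $n^C$ cannot be computed in $O(n^22^n)$ time, even with $2^{n^\gamma}$ words of advice. It holds unless Formula-SAT has non-uniform algorithms that beat $2^n$ by every polynomial factor. Under this conjecture, the following problems require $m^{\Omega(1)}$ probes per operation on instances of size $m$:
\begin{enumerate}
\item $st$-reachability, reachability counting and strong connectivity;
\item bipartite perfect matching and undirected unweighted $st$-distance;
\item Pagh's set intersection problem.
\end{enumerate}
The bounds hold for randomized data structures with unlimited preprocessing, and with only insertions or only deletions. A much weaker conjecture already rules out polylogarithmically many probes. The results are conditional, they concern worst-case update time, and the exponent is small.
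\end{abstract}

\section{Introduction}

A dynamic data structure keeps the answer to a question up to date while its input is edited. For directed reachability, strong connectivity and bipartite matching in sparse graphs, nothing much better is known than starting over after every edit. The most convincing explanation would be a polynomial lower bound in Yao's cell-probe model~\cite{Yao81}, which counts memory accesses and nothing else. The record for reachability and matching in that model is $\Omega((\log m/\log\log m)^2)$ on graphs of size $m$, due to Ko~\cite{Ko26b}.

\Patrascu~\cite{Pat10} and Abboud and Vassilevska Williams~\cite{AV14} went around this obstacle by deriving polynomial bounds from conjectures about the running time of static problems. That approach has two costs. First, the conjectures can be false. Three of the five used in~\cite{AV14} were refuted in 2026: those on $3$SUM and APSP~\cite{AlV26}, and SETH~\cite{OpenAI26,Anthropic26,Gas26}. Second, the conclusions are about the RAM. They leave open that a few probes suffice, and that the only difficulty is computing what to do with the cells that were read. The two models can differ: Larsen and Williams~\cite{LW17} showed that the online matrix-vector conjecture of~\cite{HKNS15} fails when computation is free.

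This paper removes the second cost for worst-case bounds. It does so from an assumption that the algorithms just cited do not reach.

A \emph{branching program} is a directed multigraph with a start node and a different accept node. Each edge is unlabeled or is labeled by a literal. The program accepts an assignment if some path from the start node to the accept node uses only unlabeled edges and edges with true literals. Our programs are thus nondeterministic. The \emph{size} is the larger of the number of nodes and the number of edges. A formula over $\wedge,\vee,\neg$ with $S$ leaves has an equivalent program of size $O(S)$. The \emph{truth table} of a program on $n$ variables lists its $2^n$ values. Computing the values one at a time costs the size of the program per entry. We assume that this cost cannot always be brought down to $O(n^2)$.

\begin{conjecture}[No fast truth tables]\label{conj:poly}
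There are constants $C\ge1$ and $0<\gamma\le1$ such that no randomized algorithm, even with $O(2^{n^\gamma})$ words of advice depending only on $n$, computes the truth table of a given branching program with $n$ variables and size at most $n^C$ in $O(n^22^n)$ time.
\end{conjecture}

\begin{conjecture}[No fast truth tables for large programs]\label{conj:large}
There is a constant $0<\gamma\le1$ such that, for every $\eta>0$, the same is true for programs of size at most $2^{n^\eta}$.
\end{conjecture}

The second conjecture follows from the first. Both are about time on a word RAM with $O(n)$-bit words, and the advice is no longer than the output.

We prove that Conjecture~\ref{conj:poly} implies an $m^{\Omega(1)}$ cell-probe lower bound for most of the problems studied in~\cite{AV14}, and that Conjecture~\ref{conj:large} implies a superpolylogarithmic one. To our knowledge, no superpolylogarithmic cell-probe bound for any of these problems had been derived from an assumption about running time.

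This falls short of the unconditional polynomial bound that the area is after. What we prove unconditionally is a reduction. If one of these problems can be solved with $m^{o(1)}$ probes of $m^{o(1)}$-bit words, then all polynomial-size branching programs can be evaluated exhaustively, and non-uniformly, at a cost of $O(n^2)$ per input.

\paragraph{Organization.}
Section~\ref{sec:prior} compares our results with earlier work, and Section~\ref{sec:tech} outlines the proof. Section~\ref{sec:conj} discusses the conjectures, and Section~\ref{sec:formal} states the theorems. Section~\ref{sec:prelim} fixes the model and relates the dynamic problems to one another. Section~\ref{sec:sim} turns a data structure into a truth table algorithm, and Section~\ref{sec:graph} builds the graphs that this algorithm needs. Section~\ref{sec:lb} derives the lower bounds. The problems are listed in Table~\ref{tab:problems} and the bounds in Table~\ref{tab:results}.

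\section{Prior work and our results}\label{sec:prior}

In this section we quote bounds for words of $\Theta(\log m)$ bits.

\paragraph{Reachability.}
The bounds of Fredman and Saks~\cite{FS89} and of \Patrascu\ and Demaine~\cite{PD06} give up to $\Omega(\log m)$ probes for fully dynamic reachability. Larsen and Yu~\cite{LY23} proved $\tilde\Omega(\log^{3/2}m)$ for insertions into a DAG. Ko~\cite{Ko26b}, building on~\cite{Ko26a}, raised this to $\Omega((\log m/\log\log m)^2)$, the level that Larsen~\cite{Lar12} had reached for weighted range counting. Kouck\'y, Loff, Molli and Saks~\cite{KLMS26} propose a natural proofs barrier at about this level.

Under Conjecture~\ref{conj:poly} we obtain $m^{\Omega(1)}$, already for two fixed vertices of a DAG. Our model includes that of~\cite{Ko26b}, which has worst-case update time and expected query time. Ko's graphs have depth two, whereas ours have polynomial depth.

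\paragraph{Strong components, matching and distances.}
Abboud and Vassilevska Williams reduced $st$-reachability to strong connectivity and to bipartite perfect matching. Those reductions preserve the number of probes, so both problems inherit our bound. So do the counting problems SC2, AppxSCC, MaxSCC and \#SSR, for which the strongest bounds in~\cite{AV14} rested on SETH. Our graphs are layered, so the bound also holds for the distance between two fixed vertices of an undirected unweighted graph.

\paragraph{Pagh's problem.}
Here an update creates the intersection of two existing sets. Polynomial RAM bounds were derived in~\cite{Pat10,AV14}, and the cell-probe record is again Ko's~\cite{Ko26b}. We obtain $m^{\Omega(1)}$ probes, both for membership queries and for emptiness queries. If updates may also create unions, it is enough to assume Conjecture~\ref{conj:poly} for general circuits.

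\paragraph{Worst-case and amortized time.}
Incremental $st$-reachability takes constant amortized time on the RAM, and so does decremental $st$-reachability in DAGs~\cite{Ita88}. Under Conjecture~\ref{conj:poly}, neither algorithm can be deamortized without a polynomial loss, even if computation is free. Ko~\cite{Ko26b} proves an unconditional gap of about $\log^2m$ between the two measures for a streaming problem.

\paragraph{Other conditional bounds.}
\Patrascu's multiphase conjecture~\cite{Pat10}, read in the cell-probe model, implies polynomial bounds for many of these problems. But it is itself a cell-probe lower bound. Dvo\v{r}\'ak, Kouck\'y, Kr\'al and Sl\'ivov\'a~\cite{DKKS21} derive bounds for restricted static data structures from the network coding conjecture, which is also information-theoretic.

Closest to our work are Abboud and Vassilevska Williams~\cite{AV21} and Gajulapalli, Golovnev, King and Saraogi~\cite{GGKS26}. They use non-uniform hypotheses about running time to handle static data structures with unlimited preprocessing. Their query algorithms still pay for computation, and ours do not. Williams~\cite{Wil24} derives non-uniform lower bounds from a running-time conjecture in the setting of threshold circuits.

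\paragraph{What is not covered.}
We prove nothing about amortized cell-probe complexity. Our instances are in fact easy in that sense, since a single long operation could read the graph and write down the answers to all the queries that we ask. We also prove nothing about the multiphase problem, subgraph connectivity, subgraph connectedness, subset union or approximate diameter. We have not optimized the exponent, and the method does not come near the linear upper bound.

\section{Description of our techniques}\label{sec:tech}

\paragraph{Paying for free computation.}
An operation that makes $\tau$ probes of $w$ bits sees only $\tau w$ bits. Its behavior is therefore a table with $2^{O(\tau w)}$ entries, and a RAM that holds this table executes the operation in $O(\tau)$ steps.

If $\tau w=m^\delta$, the table is far too large for a computation whose length is polynomial in $m$. So we run the data structure inside a computation of length about $2^n$, on instances of size only $m=n^{O(1)}$. For small $\delta$ the table is then negligible, although $m$ is a large power of $n$. Tabulating small instances is the idea of the Four Russians~\cite{ADKF70} and of Fredman's shortest path algorithm~\cite{Fre76}.

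The result is a speedup by a polynomial in $n$, which is polylogarithmic in the total running time. For triangle detection and Orthogonal Vectors, the problems behind most reductions in~\cite{AV14}, larger speedups over brute force are known anyway. We need a problem for which they are not. Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHVW16} used branching programs for a similar purpose in their work on edit distance.

\paragraph{A warm-up with sets.}
Fix all but $\log B$ variables of a circuit with $B$ gates. Each gate now defines a subset of the $B$ remaining assignments. A data structure that supports unions and intersections builds all these sets with $B$ updates. It then reports the $B$ values of the output gate with $B$ membership queries. That is two operations per entry of the truth table, however large the circuit is.

\paragraph{Storing a truth table in a smaller graph.}
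Reachability needs more work. A branching program is already a reachability instance, but changing one variable can change many of its edges. A separate copy of the program for each assignment has more edges than the table has entries. We need a graph that is cheap to build compared with the number of entries that its reachability relation contains. Its vertices then cannot remember the assignment, although the program must read each variable many times and always see the same value.

We view an assignment as a point $a$ and a direction $b$ in $\mathbb Z^4$. A path in our graph walks along $a,a+b,a+2b,\dots$, changing one coordinate at a time. It remembers only its position, the sum of the squares of its steps, and a node of the program. Each step is guessed afresh. From the step and the position, the path deduces one coordinate of $a$ and one of $b$, and it may use them to advance the program.

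The query specifies where the walk ends and what the sum of squares must be. By strict convexity only the straight walk qualifies, so all the guesses were consistent. With coordinates of range $Q$, the graph has $Q^7B^{O(1)}$ edges and represents $Q^8$ assignments. Forcing straight paths by convexity goes back to Behrend~\cite{Beh46}. It underlies the unique-path graphs of Hesse~\cite{Hes03} and of Coppersmith and Elkin~\cite{CE06}. We add to such a graph a program that reads the parameters of its own path.

\paragraph{Partially dynamic problems.}
As in~\cite{AV14}, we select a source and a target with two binary trees, and we undo operations by restoring the cells that they overwrote.

\begin{table}[t]\small\centering
\begin{tabular}{|l|l|l|}
\hline
Problem & Maintain & Query\\ \hline
$st$-Reach & digraph, fixed $s,t$ & Does $s$ reach $t$?\\
SS-Reach & digraph, fixed $s$ & Given $v$, does $s$ reach $v$?\\
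$ST$-Reach & digraph, fixed sets $S,T$ & Does every vertex of $S$ reach all of $T$?\\
\#SSR & digraph, fixed $s$ & Given $k$, does $s$ reach fewer than $k$ vertices?\\
SC & digraph & Is it strongly connected?\\
SC2 & digraph & Are there more than two strong components?\\
AppxSCC & digraph, constant $k\geq2$ & Are there two strong components, or more than $k$?\\
MaxSCC & digraph & How large is the largest strong component?\\
BPMatch & bipartite graph & Is there a perfect matching?\\
BWMatch & weighted bipartite graph & What is the largest weight of a matching?\\
$st$-SP & undirected graph, fixed $s,t$ & What is the distance from $s$ to $t$?\\ \hline
PP & sets $X_1,X_2,\dots$ & Given $y$ and $i$, is $y\in X_i$?\\
$\emptyset$-PP & sets $X_1,X_2,\dots$ & Given $i$, is $X_i$ empty?\\ \hline
\end{tabular}
\caption{The problems, named as in~\cite{AV14}. A graph update inserts or deletes an edge. A set update appends $X_i\cap X_j$ to the list. The variant \PPU\ of PP can also append $X_i\cup X_j$.}
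\label{tab:problems}
\end{table}

\begin{table}[t]\small\centering
\begin{tabular}{|l|l|l|}
\hline
Truth tables assumed hard for & Problems & Lower bound on $\tau w$\\ \hline
programs of size $n^{C}$ (Conjecture~\ref{conj:poly}) & all of Table~\ref{tab:problems} & $m^{\Omega(1)}$\\
programs of size $2^{C\log^kn}$, which include $\mathsf{NC}^k$ & all of Table~\ref{tab:problems} & $2^{\Omega((\log m)^{1/k})}$\\
programs of size $2^{n^\eta}$, every $\eta>0$ (Conjecture~\ref{conj:large}) & all of Table~\ref{tab:problems} & not $(\log m)^{O(1)}$\\
general circuits of size $n^C$ & \PPU & $m^{\Omega(1)}$\\ \hline
\end{tabular}
\caption{Our bounds on the number $\tau$ of probes per operation times the word length $w$.}
\label{tab:results}
\end{table}

\section{The conjectures}\label{sec:conj}

\paragraph{Definitions.}
Let $S(n)$ be a size bound and $0<\gamma\le1$. We call size $S$ \emph{$\gamma$-hard} if there is no randomized algorithm with the following property. For all large $n$, given $O(2^{n^\gamma})$ words of advice that depend only on $n$, it computes the truth table of every branching program with $n$ variables and size at most $S(n)$, in $O(n^22^n)$ time and with probability at least $2/3$.

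Conjecture~\ref{conj:poly} says that some polynomial size is $\gamma$-hard for some $\gamma$. Conjecture~\ref{conj:large} says that, for some $\gamma$, every size $2^{n^\eta}$ is $\gamma$-hard. We use the same term for circuits. These have $\wedge$ and $\vee$ gates of fan-in two, with literals and constants as inputs, and their size is the number of gates.

\paragraph{Satisfiability.}
Conjecture~\ref{conj:poly} holds if exhaustive search is optimal for Formula-SAT up to a polynomial factor, against algorithms with subexponential advice.

\begin{proposition}\label{prop:sat}
If Conjecture~\ref{conj:poly} is false, then for all $C,K\ge1$ and $0<\gamma\le1$, satisfiability of branching programs with $n$ variables and size $n^C$ can be decided in randomized time $O(2^n/n^K)$ with $O(2^{n^\gamma})$ words of advice.
\end{proposition}

\begin{proof}
Let $k=\lceil(K+2)\log n\rceil$. Take the $2^k$ programs obtained by fixing the last $k$ variables, and join them in parallel between a new start node and a new accept node. The result has $n-k$ variables and polynomial size. It is satisfiable exactly when the given program is. Compute its truth table in time $O(n^22^{n-k})=O(2^n/n^K)$ and look for a $1$.
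\end{proof}

The same construction applies to Conjecture~\ref{conj:large}, with $k$ a small power of $n$. If that conjecture is false, satisfiability of circuits of depth $n^{\eta}$ has non-uniform algorithms running in time $2^{n-n^{\eta}}$, for some $\eta>0$.

\paragraph{Evidence and caution.}
Williams~\cite{Wil14} gave fast exhaustive evaluation for $\mathsf{ACC}^0$ circuits. We know of no such algorithm for general formulas or branching programs. A deterministic one without advice would imply that $\mathsf{NEXP}$ has no polynomial-size formulas, by Theorem~\ref{thm:williams} below. The algorithm of~\cite{Gas26} for bounded-width constraints takes time $2^{O(L/\sqrt{\log L})}$ on instances of total width $L$. This exceeds $2^n$ when $L=n^C$ and $C>1$.

Still, Conjecture~\ref{conj:poly} forbids small savings, and it allows advice. We do not know how to derive it from a hypothesis that forbids only savings of $2^{\Omega(n)}$. For this reason we state the reduction for all program sizes, so that weaker assumptions give correspondingly weaker bounds.

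\section{Formal statement of our results}\label{sec:formal}

A \emph{$(\tau,w)$-structure} is a randomized cell-probe data structure with $w$-bit words and at most $\tau$ probes per operation; Section~\ref{sec:prelim} gives the details. A \emph{family} consists of one $(\tau(m),w(m))$-structure for each size $m$, with no uniformity requirement. Throughout, $\Pi$ is any problem in Table~\ref{tab:problems}. The graph problems may be incremental, decremental or fully dynamic. Logarithms are to base two.

\begin{theorem}\label{thm:main}
If Conjecture~\ref{conj:poly} holds with constants $C$ and $\gamma$, then every family of data structures for $\Pi$ satisfies
\[
\tau(m)\,w(m)\ \ge\ m^{\gamma/(65C)}
\]
for infinitely many $m$.
\end{theorem}

\begin{theorem}\label{thm:weak}
Each of the following bounds holds for every family and infinitely many $m$.
\begin{itemize}
\item If size $2^{C\log^kn}$ is $\gamma$-hard for some $C,k\geq1$ and $\gamma$, then $\Pi$ requires $\tau w\ge2^{\delta(\log m)^{1/k}}$, where $\delta>0$ depends only on $C,k,\gamma$.
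\item If Conjecture~\ref{conj:large} holds, then for every $k\ge1$, $\Pi$ requires $\tau w\ge\log^km$.
\item If size $n^C$ is $\gamma$-hard for circuits, then \PPU\ requires $\tau w\ge m^{\gamma/(2C)}$.
\end{itemize}
\end{theorem}

The bounds for $\Pi$ come from the following unconditional reduction.

\begin{theorem}\label{thm:reduction}
For each $\Pi$ there are constants $c,\kappa$ and an algorithm with the following property. Let $B\ge2$ be a power of two, and let $n\ge64\log B$. Suppose that $\Pi$ has a $(\tau,w)$-structure for size $m=cB^{64}$, and that $\kappa\tau w\le n$. Then, given a suitable advice string of at most $2^{\kappa\tau w}$ words, the algorithm computes the truth table of any branching program with $n$ variables and size at most $B$ in time $O(n\,\tau w\,2^n)$, with probability at least $2/3$. If the data structure is deterministic, so is the algorithm, and the time is $O(\tau w\,2^n)$.
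\end{theorem}

The reduction also gives a barrier to upper bounds. Call a deterministic family \emph{explicit} if its preprocessing, and each step of each operation, can be computed uniformly in time $2^{m^{o(1)}}$.

\begin{corollary}\label{cor:nexp}
If $\Pi$ has an explicit family with $\tau w=m^{o(1)}$, then $\mathsf{NEXP}$ does not have polynomial-size formulas.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

\subsection{The cell-probe model}

A data structure for \emph{size} $m$ must handle all instances that never have more than $m$ vertices or more than $m$ edges. For the set problems, $m$ bounds the universe and the number of sets. The name of an operation, including its arguments, has $O(\log m)$ bits. So does each answer, since we use only unit edge weights.

A $(\tau,w)$-structure has $2^w$ cells of $w$ bits, where $w\ge\log m$ and $\tau\ge1$. A random seed of any length is drawn at the start and can be consulted for free. The initial memory is an arbitrary function of the seed and the initial instance.

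An operation makes at most $\tau$ probes. A probe reads one cell and may then overwrite it. The addresses, the values written, the decision to stop and the answer are arbitrary functions of the seed, the name of the operation, and the words that this operation has read so far. Nothing else is retained between operations.

We ask only that, for each fixed legal sequence of updates followed by one query, the answer be correct with probability at least $2/3$. This covers zero-error structures with expected query time $\tau$, because by Markov's inequality we can stop their queries after $3\tau$ probes. A fully dynamic structure is in particular incremental and decremental. So it suffices to treat those two cases.

\subsection{Encodings}

The next definition isolates what the simulation needs. In it, ``program'' means either branching program or circuit.

\begin{definition}\label{def:enc}
Let $B\le2^\ell\le m$. An \emph{$(\ell,B,m)$-encoding} in a dynamic problem consists of:
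\begin{itemize}
\item an initial instance, which depends only on $\ell$ and $B$;
\item for each program $P$ with $\ell$ variables and size at most $B$, a \emph{setup}, which is a sequence of updates computable from $P$ in $O(2^\ell)$ time;
\item for each such $P$ and each $x\in\{0,1\}^\ell$, a \emph{test}, which is a sequence of updates followed by one query, computable in $O(\log m)$ further time.
\end{itemize}
Starting from the initial instance, the setup followed by any single test must be a legal sequence within size $m$. The value $P(x)$ must be computable in constant time from the correct answer to the query.
\end{definition}

In particular, a setup has $O(2^\ell)$ operations and a test has $O(\log m)$. We always use families of encodings, each given by one algorithm, with hidden constants that do not depend on $\ell$, $B$ or $m$.

\subsection{From $st$-Reach to the other graph problems}

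Call an encoding in $st$-Reach \emph{layered} if the vertices are partitioned into fixed layers $0,\dots,\Lambda$, with $s$ alone in layer $0$ and $t$ alone in layer $\Lambda$, and every edge that is ever present leads from one layer to the next. The constructions below for SC and BPMatch are those of~\cite{AV14}.

\begin{lemma}\label{lem:others}
A layered $(\ell,B,m)$-encoding in incremental (decremental) $st$-Reach gives an $(\ell,B,O(m))$-encoding in the incremental (decremental) version of every graph problem in Table~\ref{tab:problems}.
\end{lemma}

\begin{proof}
Let $V$ be the vertex set. In each case an update becomes one update of the same kind. Everything that we add is a fixed part of the initial instance.

\emph{SS-Reach and $ST$-Reach.} Both contain $st$-Reach as a special case.

\emph{\#SSR.} Add $|V|$ new vertices, each with an edge from $t$. Then $s$ reaches fewer than $|V|$ vertices exactly when it does not reach $t$.

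\emph{SC and MaxSCC.} Add the edges $(v,s)$ for $v\ne s$ and $(t,v)$ for $v\ne t$. A simple path from $s$ to $t$ uses none of them, so they do not affect whether $s$ reaches $t$. If it does, any two vertices are joined through $s$ and $t$. Hence the graph is strongly connected exactly when $s$ reaches $t$. Equivalently, its largest strong component has $|V|$ vertices.

\emph{SC2 and AppxSCC.} Take the graph for SC. Add an isolated vertex, and add vertices $y_1,\dots,y_k$ with edges $(t,y_i)$ and $(y_i,s)$. For SC2, take $k=2$. If $s$ reaches $t$, there are exactly two strong components. Otherwise no $y_i$ lies on a cycle, and there are more than $k$.

\emph{BPMatch and BWMatch.} Create a vertex $u_{\rm out}$ for each $u\neq t$ and a vertex $v_{\rm in}$ for each $v\ne s$. Join $u_{\rm out}$ to $v_{\rm in}$ when $(u,v)$ is an edge, and also when $u=v$. A path from $s$ to $t$ gives a perfect matching, in which every vertex off the path is matched to its own copy. Conversely, a perfect matching defines a bijection from $V\setminus\{t\}$ to $V\setminus\{s\}$. Iterating it from $s$ never repeats a vertex, so it traces a path to $t$. With unit weights, a matching is perfect exactly when its weight is $|V|-1$.

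\emph{$st$-SP.} Forget the directions. A path with $\Lambda$ edges from $s$ to $t$ must advance one layer with every edge. So the distance is $\Lambda$ exactly when $s$ reaches $t$ in the directed graph.
\end{proof}

\section{Truth tables from data structures}\label{sec:sim}

\begin{lemma}[Simulation]\label{lem:sim}
For each family of encodings in a dynamic problem there are a constant $\kappa$ and an algorithm with the following property. Suppose that the family contains an $(\ell,B,m)$-encoding and that the problem has a $(\tau,w)$-structure for size $m$. Let $n\ge\max\{\ell,\kappa\tau w\}$. Then, with at most $2^{\kappa\tau w}$ words of advice, the algorithm computes the truth table of any program with $n$ variables and size at most $B$ in time $O(n\,\tau w\,2^n)$, with probability at least $2/3$. For a deterministic structure the algorithm is deterministic and takes time $O(\tau w\,2^n)$.
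\end{lemma}

\begin{proof}
We first replace the seed by a short one, then describe the advice, and finally give the algorithm.

\paragraph{Few seeds.}
This step is Newman's argument~\cite{New91}. A program with $\ell$ variables and size at most $B$ has a description of $O(m\log m)$ bits, since $B\le2^\ell\le m$. So there are $2^{O(m\log m)}$ pairs $(P,x)$. Each pair determines one sequence of operations: the setup for $P$, followed by the test for $x$. A random seed gives a wrong answer on this sequence with probability at most $1/3$.

Draw $R$ independent seeds. By Hoeffding's inequality, more than $2R/5$ of them are wrong on a given pair with probability at most $e^{-2R/225}$. By a union bound, for some power of two $R=O(m^2)$ there is a list of $R$ seeds of which at most $2R/5$ are wrong on any one pair. Fix such a list.

\paragraph{The advice.}
Besides the parameters, the advice has two parts for each of the $R$ seeds. The first is the memory produced by preprocessing the initial instance, which takes $2^w$ words.

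The second is a \emph{transition table}. It has one entry for each operation name and each sequence of at most $\tau$ words of $w$ bits. The entry says what the operation does after reading that sequence. It gives the value to be left in the cell just read, if there is one, and then either the next address or an instruction to stop, together with the answer.

There are $m^{O(1)}$ operation names, and $\log m\le w$. Hence the advice has
\[
R\cdot\bigl(2^w+m^{O(1)}\,2^{\tau w}\bigr)\ \le\ 2^{\kappa\tau w}
\]
words for a suitable constant $\kappa$. It does not depend on the input program. Since $\kappa\tau w\le n$, every index into the advice fits in a machine word, and we can copy the advice into working memory in $O(2^n)$ time.

With these tables a probe is simulated in constant time. Whenever a probe overwrites a cell, we push the address and the old value on a stack. Any suffix of the simulation can then be undone in time proportional to its length.

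\paragraph{The algorithm.}
Go through the $2^{n-\ell}$ assignments to the last $n-\ell$ variables. For each one, substitute it into the input program, in $O(B)$ time, to obtain a program $P$ with $\ell$ variables and size at most $B$. Then repeat the following $100n+1$ times.
\begin{enumerate}
\item Choose one of the $R$ seeds uniformly at random, and use its memory and its transition table.
\item Simulate the setup for $P$.
\item For each $x\in\{0,1\}^\ell$, simulate the test for $x$, record the value of $P(x)$ that the answer indicates, and undo the test.
\item Undo the setup.
\end{enumerate}
For each $x$, output the majority of the recorded values.

\paragraph{Correctness.}
Step~4 restores the initial memory, and each test is undone before the next one starts. So the answer recorded for $x$ is exactly the answer that the data structure gives, with the chosen seed, on the sequence determined by $(P,x)$. It is wrong with probability at most $2/5$, independently in different repetitions. By Hoeffding's inequality the majority is wrong with probability at most $e^{-(100n+1)/50}\le e^{-2n}$. The whole table is therefore correct with probability at least $1-2^ne^{-2n}\ge2/3$.

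\paragraph{Running time.}
One repetition simulates and undoes $O(2^\ell\log m)$ operations, in time $O(2^\ell\tau\log m)=O(2^\ell\tau w)$. Multiplying by $O(n)$ repetitions and $2^{n-\ell}$ assignments gives $O(n\,\tau w\,2^n)$. A deterministic structure needs one seed and one repetition.
\end{proof}

\section{From branching programs to reachability}\label{sec:graph}

Let $B\ge2$ be a power of two, and put
\[
Q=B^8,\qquad \ell=8\log Q=64\log B .
\]
We write $[N)$ for $\{0,\dots,N-1\}$. Let $P$ be a branching program with $\ell$ variables and size at most $B$. Number its nodes by elements of $[B)$, so that $0$ is the start node and $1$ is the accept node.

Split the variables into eight blocks of $\log Q$ bits, and read each block as an integer. An assignment is then a pair $x=(a,b)$ with $a,b\in[Q)^4$. For $k\in\{1,2,3,4\}$ and $\alpha,\beta\in[Q)$, call an edge of $P$ \emph{open for $(k,\alpha,\beta)$} if one of the following holds:
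\begin{itemize}
\item it is unlabeled;
\item its variable lies in block $a_k$ or block $b_k$, and its literal is true when $a_k=\alpha$ and $b_k=\beta$.
\end{itemize}

\paragraph{The host graph $H$.}
This graph depends only on $B$. Its vertices are the tuples
\[
(\lambda,r,e,u)\ \in\ \{0,\dots,4B\}\times[2BQ)^4\times[4BQ^2)\times[B).
\]
Here $\lambda$ is the layer, $r$ is a position, $e$ is a sum of squares, and $u$ is a node of the program.

For $\lambda<4B$ write $\lambda=4j+k-1$ with $j\in[B)$ and $k\in\{1,2,3,4\}$. We call $j$ the \emph{round}. Let $\mathbf 1_k$ be the $k$th unit vector. For each $\beta\in[Q)$ and $u'\in[B)$, the graph $H$ has the edge
\begin{equation}\label{eq:edge}
(\lambda,\ r,\ e,\ u)\ \longrightarrow\ (\lambda+1,\ r+\beta\mathbf 1_k,\ e+\beta^2,\ u'),
\end{equation}
provided that the right-hand side is a vertex and that
\[
\alpha:=r_k-j\beta\ \in\ [Q).
\]
Each layer has $(2BQ)^4\cdot4BQ^2\cdot B=64B^{54}$ vertices, which is a power of two. So $H$ has $O(B^{55})$ vertices. The number of candidate edges~\eqref{eq:edge} is
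\[
4B\cdot64B^{54}\cdot Q\cdot B=256B^{64}=O(2^\ell).
\]

\paragraph{The graph $G_P$.}
This is the subgraph of $H$ that keeps the edge~\eqref{eq:edge} if $u'=u$, or if $P$ has an edge from $u$ to $u'$ that is open for $(k,\alpha,\beta)$. We can tabulate the second condition for all $(k,\alpha,\beta,u,u')$ in time $O(Q^2B^2)$. After that, each candidate edge is examined in constant time. Thus we can list the edges of $G_P$, and the edges of $H$ that are not in $G_P$, in $O(2^\ell)$ time.

For $x=(a,b)$, let $\|b\|^2=\sum_kb_k^2$ and define
\[
p_x=(0,\ a,\ 0,\ 0),\qquad q_x=(4B,\ a+Bb,\ B\|b\|^2,\ 1).
\]
Both are vertices, because $a_k+Bb_k<2BQ$ and $B\|b\|^2<4BQ^2$.

\begin{lemma}\label{lem:graph}
$P$ accepts $x$ if and only if $p_x$ reaches $q_x$ in $G_P$.
\end{lemma}

\begin{proof}
Suppose that there is a path from $p_x$ to $q_x$. Let $\beta_{j,k}$ be the value of $\beta$ on its edge leaving layer $4j+k-1$. Comparing the two endpoints gives
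\[
\sum_{j\in[B)}\beta_{j,k}=Bb_k\quad\text{for each }k,
\qquad
\sum_{j,k}\beta_{j,k}^2=B\|b\|^2 .
\]
Therefore
\[
\sum_{j,k}(\beta_{j,k}-b_k)^2
=B\|b\|^2-2\sum_kb_k\cdot Bb_k+B\|b\|^2=0,
\]
and $\beta_{j,k}=b_k$ for all $j$ and $k$.

When the path leaves layer $4j+k-1$, it has made $j$ steps in coordinate $k$. So $r_k=a_k+jb_k$, and this edge has $\alpha=a_k$ and $\beta=b_k$. Every change of $u$ along the path thus follows an edge of $P$ that is unlabeled or whose literal is true under $x$. Since $u$ goes from $0$ to $1$, the program accepts $x$.

Conversely, suppose that $P$ accepts $x$. Take a simple accepting path, with edges $f_0,\dots,f_{g-1}$, where $g<B$. Each $f_j$ is open for $(k_j,a_{k_j},b_{k_j})$ for some $k_j$. Start at $p_x$, and use $\beta=b_k$ when leaving layer $4j+k-1$. Move $u$ along $f_j$ when $j<g$ and $k=k_j$, and otherwise leave $u$ unchanged.

As before, $\alpha=a_k\in[Q)$ at every step. The coordinates of $r$ and the number $e$ increase monotonically to their values in $q_x$, so they stay in range. Hence all these edges belong to $G_P$, and the path ends at $q_x$.
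\end{proof}

\begin{lemma}[$st$-Reach]\label{lem:st}
Incremental and decremental $st$-Reach both have layered $(\ell,B,O(B^{64}))$-encodings of branching programs.
\end{lemma}

\begin{proof}
Add a complete binary tree with root $s$, directed away from $s$, whose leaves are the vertices of layer $0$. Add a second one with root $t$, directed towards $t$, whose leaves are the vertices of layer $4B$. Both have height $h=6+54\log B$. Together with the trees, $H$ is layered and has $O(B^{64})$ vertices and edges.

In the incremental case the initial instance has all the vertices and no edges. The setup inserts the edges of $G_P$. The test for $x$ inserts the $2h$ tree edges on the paths from $s$ to $p_x$ and from $q_x$ to $t$, and then asks the query.

In the decremental case the initial instance is $H$ together with both trees. The setup deletes the edges of $H$ that are not in $G_P$. For each internal tree vertex on those same two paths, the test deletes the edge joining it to its child off the path. This makes $2h$ deletions. The test then asks the query.

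In both cases, at the time of the query, $p_x$ is the only vertex of layer $0$ that $s$ reaches, and $q_x$ is the only vertex of layer $4B$ that reaches $t$. By Lemma~\ref{lem:graph}, $s$ reaches $t$ exactly when $P$ accepts $x$. The setup takes $O(2^\ell)$ time to produce, and a test takes $O(h)=O(\log m)$.
\end{proof}

\begin{lemma}[Pagh's problem]\label{lem:pp}
PP and $\emptyset$-PP have $(\ell,B,O(B^{64}))$-encodings of branching programs.
\end{lemma}

\begin{proof}
The universe $U$ is the last layer of $H$. The initial sets are $U$ and, for each $y\in U$, the sets $\{y\}$ and $U\setminus\{y\}$.

For a vertex $v$, let $X_v$ be the set of elements of $U$ that $v$ does not reach in $G_P$. If $v\in U$, then $X_v=U\setminus\{v\}$ is an initial set. Otherwise $X_v$ is the intersection of $U$ with the sets $X_{v'}$ of the out-neighbors $v'$ of $v$. The setup builds all the sets $X_v$, from the last layer to the first, with one update per edge of $G_P$. While producing it, we record the index of each $X_v$.

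By Lemma~\ref{lem:graph}, $P$ accepts $x$ exactly when $q_x\notin X_{p_x}$. For PP the test is this membership query. For $\emptyset$-PP it creates $X_{p_x}\cap\{q_x\}$ and asks whether the new set is empty.
\end{proof}

We also record the warm-up of Section~\ref{sec:tech}.

\begin{lemma}[Unions and intersections]\label{lem:ppu}
For every power of two $B\geq2$, \PPU\ has a $(\log B,B,O(B))$-encoding of circuits.
\end{lemma}

\begin{proof}
The universe is $\{0,1\}^{\log B}$. The initial sets are the empty set, the whole universe, and the set of satisfying assignments of each literal. The setup goes through the gates in topological order. With one union or intersection per gate, it creates the set of assignments that make that gate true. The test for $x$ asks whether $x$ lies in the set of the output gate.
\end{proof}

\section{The lower bounds}\label{sec:lb}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
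By Lemmas~\ref{lem:others}, \ref{lem:st} and~\ref{lem:pp}, there is a constant $c\geq1$ such that $\Pi$ has a $(64\log B,B,cB^{64})$-encoding of branching programs for every power of two $B\ge2$. Apply Lemma~\ref{lem:sim}.
\end{proof}

It remains to choose the parameters.

\begin{lemma}\label{lem:param}
Let $S(n)\ge2$ satisfy $\log S(n)=o(n)$. Let $B(n)$ be the least power of two that is at least $S(n)$, and let $m(n)=cB(n)^{64}$. If a family for $\Pi$ satisfies $\tau(m(n))\,w(m(n))=o(n^\gamma)$, where $0<\gamma\le1$, then size $S$ is not $\gamma$-hard.
\end{lemma}

\begin{proof}
For large $n$ we have $64\log B(n)\le n$ and $\kappa\tau w\le n^\gamma\le n$. Theorem~\ref{thm:reduction} then gives an algorithm with at most $2^{n^\gamma}$ words of advice and running time $O(n\,\tau w\,2^n)=O(n^22^n)$.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:main}}
If Conjecture~\ref{conj:poly} holds with constants $C$ and $\gamma$, then every family for $\Pi$ satisfies $\tau w\ge m^{\gamma/(65C)}$ for infinitely many $m$.
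\end{reminder}

\begin{proof}
Suppose that the inequality fails for all large $m$. Take $S(n)=n^C$, so that $m(n)=O(n^{64C})$. At size $m(n)$ we then have $\tau w=O(n^{64\gamma/65})=o(n^\gamma)$. By Lemma~\ref{lem:param}, size $n^C$ is not $\gamma$-hard, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
In each case, suppose that the stated bound fails for all large $m$.

For the first item, take $S(n)=2^{C\log^kn}$ and $\delta=\gamma/(2(65C)^{1/k})$. For large $n$ we have $\log m(n)\le65C\log^kn$. Hence $\tau w<2^{\delta(\log m(n))^{1/k}}\le n^{\gamma/2}$, and Lemma~\ref{lem:param} gives a contradiction.

For the second item, take $S(n)=2^{n^\eta}$ with $\eta=\gamma/(2k)$. Then $\log m(n)=O(n^\eta)$, so $\tau w<\log^km(n)=O(n^{\gamma/2})$. Lemma~\ref{lem:param} again gives a contradiction.

For the third item, let $B$ be the least power of two that is at least $n^C$. Lemma~\ref{lem:ppu} gives an encoding with $\ell=O(\log n)$ and $m=O(n^C)$, so $\tau w=O(n^{\gamma/2})$. By Lemma~\ref{lem:sim}, size $n^C$ is not $\gamma$-hard for circuits.
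\end{proof}

For the corollary we use the following case of a theorem of Williams.

\begin{theorem}[\cite{Wil14}]\label{thm:williams}
Suppose that, for all constants $C$ and $K$, satisfiability of formulas with $n$ variables and size $n^C$ can be decided deterministically in time $O(2^n/n^K)$. Then $\mathsf{NEXP}$ does not have polynomial-size formulas.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:nexp}]
Fix a polynomial bound on the size of the programs, so that $m=n^{O(1)}$ and $\tau w=n^{o(1)}$. The advice in Theorem~\ref{thm:reduction} consists of the initial memory and the transition table. For an explicit family both can be computed in time $2^{n^{o(1)}}$. So truth tables of programs of any polynomial size can be computed deterministically, without advice, in time $O(n2^n)$.

The construction in Proposition~\ref{prop:sat} then decides satisfiability of polynomial-size formulas in time $O(2^n/n^K)$ for every $K$. Since $K$ is arbitrary, the polynomial cost of passing from word operations to bit operations does not matter. Theorem~\ref{thm:williams} completes the proof.
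\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHVW16}
A.~Abboud, T.~D. Hansen, V.~Vassilevska Williams, and R.~Williams.
Simulating branching programs with edit distance and friends: or: a polylog shaved is a lower bound made.
In \emph{STOC}, 2016.

\bibitem{AV14}
A.~Abboud and V.~Vassilevska Williams.
Popular conjectures imply strong lower bounds for dynamic problems.
In \emph{FOCS}, 2014. arXiv:1402.0054.

\bibitem{AV21}
A.~Abboud and V.~Vassilevska Williams.
Fine-grained hardness for edit distance to a fixed sequence.
In \emph{ICALP}, 2021.

\bibitem{AlV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem{ADKF70}
V.~L. Arlazarov, E.~A. Dinic, M.~A. Kronrod, and I.~A. Faradzev.
On economical construction of the transitive closure of an oriented graph.
\emph{Soviet Math. Dokl.}, 11:1209--1210, 1970.

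\bibitem{Beh46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem{Anthropic26}
Claude (Anthropic).
A $2^{o(n)}$ time algorithm for 3-SAT.
Preprint, 2026.

\bibitem{CE06}
D.~Coppersmith and M.~Elkin.
Sparse sourcewise and pairwise distance preservers.
\emph{SIAM J. Discrete Math.}, 20(2):463--501, 2006.

\bibitem{DKKS21}
P.~Dvo\v{r}\'ak, M.~Kouck\'y, K.~Kr\'al, and V.~Sl\'ivov\'a.
Data structures lower bounds and popular conjectures.
In \emph{ESA}, 2021.

\bibitem{Fre76}
M.~L. Fredman.
New bounds on the complexity of the shortest path problem.
\emph{SIAM J. Comput.}, 5(1):83--89, 1976.

\bibitem{FS89}
M.~L. Fredman and M.~E. Saks.
The cell probe complexity of dynamic data structures.
In \emph{STOC}, 1989.

\bibitem{GGKS26}
K.~Gajulapalli, A.~Golovnev, S.~King, and S.~Saraogi.
Online orthogonal vectors revisited.
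arXiv:2605.04798, 2026.

\bibitem{Gas26}
S.~Gaspers.
A refutation of \#ETH via Ring CSPs, and its algorithmic consequences.
arXiv:2612.34699, 2026.

\bibitem{HKNS15}
M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak.
Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture.
In \emph{STOC}, 2015.

\bibitem{Hes03}
W.~Hesse.
Directed graphs requiring large numbers of shortcuts.
In \emph{SODA}, 2003.

\bibitem{Ita88}
G.~F. Italiano.
Finding paths and deleting edges in directed acyclic graphs.
\emph{Inf. Process. Lett.}, 28(1):5--11, 1988.

\bibitem{Ko26a}
Y.~K. Ko.
An $\Omega((\log n/\log\log n)^2)$ cell-probe lower bound for dynamic Boolean data structures.
arXiv:2603.25914, 2026.

\bibitem{Ko26b}
Y.~K. Ko.
Unconditional Boolean dynamic lower bounds from disjointness.
arXiv:2610.10904, 2026.

\bibitem{KLMS26}
M.~Kouck\'y, B.~Loff, T.~Molli, and M.~Saks.
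The natural proofs barrier against data-structure lower bounds. 2026.

\bibitem{Lar12}
K.~G. Larsen.
The cell probe complexity of dynamic range counting.
In \emph{STOC}, 2012.

\bibitem{LW17}
K.~G. Larsen and R.~Williams.
Faster online matrix-vector multiplication.
In \emph{SODA}, 2017.

\bibitem{LY23}
K.~G. Larsen and H.~Yu.
Super-logarithmic lower bounds for dynamic graph problems.
In \emph{FOCS}, 2023.

\bibitem{New91}
I.~Newman.
Private vs.\ common random bits in communication complexity.
\emph{Inf. Process. Lett.}, 39(2):67--71, 1991.

\bibitem{OpenAI26}
OpenAI.
The Exponential Time Hypothesis is false.
Preprint, October 2026.

\bibitem{Pat10}
M.~\Patrascu.
Towards polynomial lower bounds for dynamic problems.
In \emph{STOC}, 2010.

\bibitem{PD06}
M.~\Patrascu\ and E.~D. Demaine.
Logarithmic lower bounds in the cell-probe model.
\emph{SIAM J. Comput.}, 35(4):932--963, 2006.

\bibitem{Wil14}
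R.~Williams.
Nonuniform ACC circuit lower bounds.
\emph{J. ACM}, 61(1), 2014.

\bibitem{Wil24}
R.~Williams.
The Orthogonal Vectors Conjecture and non-uniform circuit lower bounds.
In \emph{FOCS}, 2024.

\bibitem{Yao81}
A.~C. Yao.
Should tables be sorted?
\emph{J. ACM}, 28(3):615--628, 1981.

\end{thebibliography}

\end{document}
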